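\documentclass[oneside]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\Ng}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\pd}{\partial}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

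\begin{document}

\title{A graph discretization of lower Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed Riemannian manifold, or a compact finite-dimensional RCD space, has Ricci curvature at least $K$ if and only if it is a limit of finite weighted graphs with entropic Ricci curvature at least $K$. The graphs also satisfy the Bakry--\'Emery and Ollivier bounds with the same $K$, and their spectra converge to the spectrum of the space.
\end{abstract}

\maketitle

\section{Introduction}

A discrete model of a Riemannian manifold should be close to the manifold, and it should inherit its curvature bounds. In higher dimensions polyhedra do not meet the second requirement, see \cite{Petrunin}. This led Burago, Ivanov and Kurylev \cite{BIK} to propose weighted graphs instead. They proved that any sufficiently dense net carries a graph whose spectrum is close to that of the manifold. Later work weakened their geometric assumptions, see e.g.\ \cite{Inagaki,Tiwari}. In these results curvature is a hypothesis on the manifold, and nothing is asserted about the curvature of the graph.

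Weighted graphs have several notions of Ricci curvature of their own. One is the Bakry--\'Emery condition for the graph Laplacian, see e.g.\ \cite{LY}. Another is Ollivier's contraction property \cite{Ollivier}. The third is the \emph{entropic curvature} of Erbar and Maas \cite{EM} and Mielke \cite{Mielke}. It requires the entropy to be convex along geodesics of a discrete transport distance $\W$, and is thus the discrete counterpart of the definition of Lott, Sturm and Villani.

For Ollivier's curvature, consistency with Riemannian geometry is well studied \cite{Ollivier,GW}. Much less is known for the entropic curvature. Discrete tori have nonnegative entropic curvature \cite{EM}, and Gigli and Maas \cite{GM} proved that they converge to flat tori. Mielke \cite{Mielke} treated one-dimensional Fokker--Planck equations, and Erbar \cite{Erbar} treated translation invariant jump processes in $\R^n$. Convergence of transport distances, without curvature bounds, is known for further graphs and kernels in flat spaces \cite{GT,GKM,SW}. We do not know of an earlier approximation preserving the entropic curvature bound for any non-flat manifold, even for the round sphere.

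Here we construct such approximations for all closed manifolds and for a large class of singular spaces. The constant in the curvature bound is preserved exactly, whatever its sign, and in all three senses at once.

\subsection*{The construction}
Throughout, $(M,d,\vol)$ is a compact $\mathrm{RCD}(K_0,N)$ space for some $K_0\in\R$ and $N<\infty$. The measure $\vol$ has full support and total mass $1$. We write $\Ric_M\ge K$ if $M$ is an $\mathrm{RCD}(K,\infty)$ space. For a closed connected manifold with normalized volume this has the usual meaning. For a manifold with a smooth weight $e^{-V}$ it means that $\Ric+\Hess V\ge K$. Convex bodies, compact finite-dimensional Alexandrov spaces and compact Ricci limit spaces, collapsed or not, are also included.

\begin{definition}[\cite{BIK}]
A finite set $X=\{x_i\}\subset M$ with a measure $\mu=\sum\mu_i\delta_{x_i}$, $\mu_i>0$, is an \emph{$\ep$-approximation} of $M$ if $M$ can be divided into measurable cells $V_i\subset B_\ep(x_i)$ with $\vol(V_i)=\mu_i$.
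\end{definition}

We fix the cells, identify $L^2(X,\mu)$ with the space of functions on $M$ that are constant on cells, and denote by $\Pi$ the orthogonal projection onto this space. Symmetric edge weights $w_{ij}$ turn $(X,\mu)$ into a weighted graph $\Gamma$ with Laplacian
$$
 \Delta_\Gamma f(x_i)=\frac1{\mu_i}\sum_j w_{ij}\bigl(f(x_j)-f(x_i)\bigr).
$$

Our weights are mixtures of heat kernels over many scales. Let $P_T=e^{T\Delta}$ be the heat semigroup of $M$ and $p_T$ its kernel, with $p_\infty=1$. Given $\al\in(0,\frac12)$ and a small $t>0$, put
$$
 L=\log(1/t),\qquad \Theta=e^{\sqrt L},\qquad I=[t/\Theta,\,t\Theta].
$$
As $t\to0$, $\Theta$ grows faster than all powers of $L$ and slower than all positive powers of $1/t$. Let $\nu_0=n(T)\,dT$ be the measure on $I$ given by
\be\label{e:nu0}
 n(T)=c_t\,T^{-2}\min\{T/t,\,t/T\}^\al,\qquad \int_I T\,n(T)\,dT=1 .
\ee
The second condition determines $c_t$, and $\al/2\le c_t\le\al$ for small $t$. We add a small measure $\nu_1$. If $K\le0$, it is the atom of mass $t$ at $T=\infty$. If $K>0$, it is $t\,T^{-1/2}dT$ on $[t,\al^2]$. Set $\nu=\nu_0+\nu_1$ and
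\be\label{e:k}
 k(x,y)=\int p_T(x,y)\,\nu(dT).
\ee
The graph $\Gamma(X,\mu,\al)$ on an $\ep$-approximation $(X,\mu)$ is defined by
\be\label{e:w}
 w_{ij}=\mu_i\mu_j\,k(x_i,x_j),\qquad t=(\log\ep)^{-2}.
\ee

\subsection*{Statement of the results}
The three curvatures and the distance $\W=\W_\Gamma$ are recalled in Section~\ref{sec:discrete}. We denote by $W_2$ the quadratic Wasserstein distance of $M$ and by $\mathcal P(X)$ the set of probability measures on $X$.

\begin{theorem}\label{t:main}
Let $\Ric_M\ge K$, where $K\in\R$, and let $(X^j,\mu^j)$ be arbitrary $\ep_j$-approximations of $M$ with $\ep_j\to0$. Then there are weighted graphs $\Gamma_j$ on $(X^j,\mu^j)$ with the following properties.
\begin{enumerate}
\item For all large $j$, the entropic curvature and the Bakry--\'Emery curvature of $\Gamma_j$ are at least $K$. So is its Ollivier curvature with respect to the metric $d(x,y)+\sqrt{\ep_j}\,1_{x\ne y}$.
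\item The operators $(1-\Delta_{\Gamma_j})^{-1}\Pi$ converge to $(1-\Delta)^{-1}$ in norm on $L^2(M)$. In particular, eigenvalues and eigenspaces converge.
\item If $\min_i\mu^j_i\ge\ep_j^q$ for a fixed $q$ and all large $j$, then
\be\label{e:conv}
 \sup_{\zeta_0,\zeta_1\in\mathcal P(X^j)}\bigl|\W_{\Gamma_j}(\zeta_0,\zeta_1)-W_2(\zeta_0,\zeta_1)\bigr|\to0 .
\ee
\end{enumerate}
The graph $\Gamma_j$ is $\Gamma(X^j,\mu^j,\al_j)$, where $\al_j\to0$ slowly, with all edge weights multiplied by a factor tending to $1$.
\end{theorem}

We say that $M$ is a \emph{limit} of connected weighted graphs $\Gamma_j$ if they are built on $\ep_j$-approximations of $M$ with $\ep_j\to0$ and \eqref{e:conv} holds. Convergence of this kind was introduced in \cite{GM}.

\begin{theorem}\label{t:iff}
For every $K\in\R$, one has $\Ric_M\ge K$ if and only if $M$ is a limit of finite weighted graphs of entropic curvature at least $K$.
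\end{theorem}

The ``if'' part is a standard stability argument, as in \cite{GM}. The new assertion is the ``only if'' part.

Both theorems grow out of an exact inequality for the heat kernel. For functions $\psi$ and $u>0$ on $M$ write
$$
 \delta\psi(x,y)=\psi(y)-\psi(x),\qquad \hat u(x,y)=\Lambda(u(x),u(y)),
$$
where $\Lambda$ is either the logarithmic mean $\frac{a-b}{\log a-\log b}$ or the arithmetic mean. Define
\be\label{e:E}
 E_T(u,\psi)=\frac12\iint|\delta\psi|^2\,\hat u\,p_T\,dx\,dy .
\ee

\begin{theorem}\label{t:exact}
Let $\Ric_M\ge0$, let $u$ and $\psi$ be bounded, and let $\inf u>0$. Then
$$
 E_T(u,P_s\psi)\le E_T(P_su,\psi)\qquad\text{for all } s,T>0 .
$$
\end{theorem}

\subsection*{Remarks on the proof}
In a flat torus Theorem~\ref{t:exact} holds because one Brownian translation can move both ends of an edge. This preserves the measure $p_T(x,y)\,dx\,dy$, and Jensen's inequality applies. The arguments of \cite{EM,Erbar} rest on this commutativity.

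In a curved space we replace translations by the heat kernel $\vec p_T$ on $1$-forms. The operator
$$
 \Delta_x+\Delta_y+2\,p_T^{-1}\,\vec p_T\cdot\nabla_x\nabla_y
$$
on $M\times M$ turns out to be symmetric with respect to $p_T\,dx\,dy$. If $\Ric_M\ge0$, then $|\vec p_T|\le p_T$, so this operator describes a coupling of two Brownian motions. Couplings and intertwining relations have been used to bound entropic curvature before, see \cite{Pedrotti,CM}. For the arithmetic mean, Theorem~\ref{t:exact} is close to the known fact that nonnegative Bakry--\'Emery curvature passes to subordinate semigroups, cf.\ \cite{JM}.

If $K\ne0$, the same computation gives, up to a remainder,
$$
 \tfrac d{ds}E_T(P_su,P_{\tau-s}\psi)\ \ge\ 4KE_T-2KT\,\pd_TE_T .
$$
For smooth data $E_T$ is almost linear in $T$, and the right-hand side is the desired $2KE_T$. However, a curvature bound must hold for all $u$, including those that change by huge factors across one edge. This is the reason for mixing many scales. Integration by parts against $T^{-2}dT$ replaces $T\pd_TE_T$ by $E_T$ for every $u$, and the exponent $\al$ in \eqref{e:nu0} suppresses the boundary terms. The remainder is absorbed by a positive term which plays the role of $|\Hess\psi|^2$ in Bochner's formula.

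\begin{remark}
Let $\Ric_M\ge0$, let $S_r$ be a pure jump semigroup subordinate to the heat semigroup, and let $\A$ be the integral of $E_T$ against its L\'evy measure. Since $\A$ is concave in $u$ and convex in $\psi$, Theorem~\ref{t:exact} gives $\A(u,S_r\psi)\le\A(S_ru,\psi)$. This is nonnegativity of the entropic curvature in the form of a gradient estimate. It applies, for instance, to the fractional Laplacians of $M$.
\end{remark}

\begin{remark}
Unlike the graphs of \cite{BIK}, ours are complete, and their weights are not explicit functions of the distance. The total rate of jumps longer than any fixed length is $O(t)$. We do not know whether the long edges can be removed, or whether Theorem~\ref{t:iff} holds with graphs of bounded degree.
\end{remark}

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} contains definitions and the known facts that we use. In Section~\ref{sec:bochner} we differentiate $E_T$ along the heat flow and obtain Theorem~\ref{t:exact}. The error terms are estimated in Section~\ref{sec:estimates}. In Section~\ref{sec:kernel} we bound the curvature of the kernel $k$, and in Section~\ref{sec:graph} we pass to the graph. Section~\ref{sec:transport} deals with transport distances and completes the proofs of Theorems~\ref{t:main} and~\ref{t:iff}.

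\section{Preliminaries}\label{sec:prelim}

Until the proof of Theorem~\ref{t:iff} we assume that $\Ric_M\ge K$. Constants $C_M$ depend only on $M$ and $K$. Constants $C$, and those implied by $\lesssim$, may also depend on $\al$. The parameter $t$ is small depending on these data, and $o(1)$ refers to $t\to0$ with $\al$ fixed. We write $\|\cdot\|$ for the $L^2$ norm and $|\nu|$ for the total mass of a measure. Note that $|\nu_0|$ is comparable to $\Theta^{1-\al}/t$ and $|\nu_1|\le t$.

\subsection{Discrete curvature}\label{sec:discrete}
Both means $\Lambda$ are smooth, symmetric, increasing, concave and homogeneous of degree one. Denoting partial derivatives by subscripts, we therefore have
\be\label{e:tangent}
 \Lambda(a',b')\le\Lambda_1(a,b)\,a'+\Lambda_2(a,b)\,b',
\ee
with equality at $(a',b')=(a,b)$. Also,
\be\label{e:mean}
 \frac a{1+\log^+(a/b)}\le\Lambda(a,b)\le\frac{a+b}2 .
\ee

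By a \emph{density} we mean a bounded function $u$ with $\inf u>0$ and $\int u=1$. Let $k$ be any bounded positive symmetric kernel on $M$, and put $\Delta_k\psi(x)=\int\delta\psi(x,y)k(x,y)\,dy$. For a density $u$ and a bounded function $\psi$ define
\be\label{e:AB}
\begin{aligned}
 \A(u,\psi)&=\tfrac12\iint|\delta\psi|^2\,\hat u\,k,\\
 \T(g)&=\tfrac12\iint|\delta\psi|^2\bigl(\Lambda_1\,g(x)+\Lambda_2\,g(y)\bigr)k,\\
 2\B(u,\psi)&=\T(\Delta_ku)-\iint\delta\psi\;\delta(\Delta_k\psi)\,\hat u\,k .
\end{aligned}
\ee
Here $\Lambda_1,\Lambda_2$ are evaluated at $(u(x),u(y))$. Thus $\T$ is a positive linear functional depending on $u$ and $\psi$. By \eqref{e:tangent},
\be\label{e:TA}
 \T(u)=\A(u,\psi),\qquad \T(g)\ge\A(g,\psi)\quad\text{for } g>0 .
\ee

A graph $\Gamma$ corresponds to the kernel equal to $w_{ij}/\mu_i\mu_j$ on $V_i\times V_j$. Its forms $\A_\Gamma$ and $\B_\Gamma$ are given by \eqref{e:AB} with $u,\psi\in L^2(X,\mu)$. For the arithmetic mean, the inequality $\B_\Gamma\ge K\A_\Gamma$ for all $u,\psi$ is the \emph{Bakry--\'Emery} condition $\Gamma_2\ge K\Gamma_1$, integrated against $u$.

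For the logarithmic mean, the formula
$$
 \|\xi\|_u=\sup\Bigl\{\int\xi\phi:\ \phi\in L^2(X,\mu),\ \A_\Gamma(u,\phi)\le1\Bigr\}
$$
defines a Riemannian metric on the densities on $X$. Its distance $\W$ extends continuously to $\mathcal P(X)$ and is geodesic there \cite{Maas,EM}. The \emph{entropic curvature} is at least $K$ if $\int u\log u$ is $K$-convex along $\W$-geodesics. By \cite[Theorem 4.5]{EM}, this is equivalent to $\B_\Gamma\ge K\A_\Gamma$.

Finally, the \emph{Ollivier curvature} with respect to a metric $d'$ on $X$ is at least $K$ if
$$
 \Delta_\Gamma f(x)-\Delta_\Gamma f(y)\le-Kd'(x,y)
$$
whenever $f$ is $1$-Lipschitz for $d'$ and $f(x)-f(y)=d'(x,y)$. This is the continuous time form of Ollivier's definition, cf.\ \cite{MW}.

\subsection{Heat flow on functions}
Put $\Var_Tf=P_T(f^2)-(P_Tf)^2$. The following inequalities hold for $T>0$, see \cite{AGS,AGS2}:
\begin{gather}
 |\nabla P_Tf|^2\le e^{-2KT}P_T|\nabla f|^2,\label{e:BE}\\
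 \frac{e^{2KT}-1}K\,|\nabla P_Tf|^2\le\Var_Tf\le\frac{1-e^{-2KT}}K\,P_T|\nabla f|^2 .\label{e:Poinc}
\end{gather}
Both coefficients in \eqref{e:Poinc} are $2T+O(T^2)$. For Lipschitz $f$, \eqref{e:BE} holds at every point with the local Lipschitz constant on the left.

Finite dimensionality enters through the following estimates, valid for $0<T\le1$. In them $d=d(x,y)$.
\begin{gather}
 T\,|\Delta P_Tf|^2\le C_M\bigl(e^{-2K_0T}P_T|\nabla f|^2-|\nabla P_Tf|^2\bigr),\label{e:BL}\\
 C_M^{-1}e^{-d^2/3T}\le\vol(B_{\sqrt T}(y))\,p_T(x,y)\le C_Me^{-d^2/5T},\label{e:Gauss}\\
 T\,\pd_T\log p_T\ge-C_M,\qquad T\,|\nabla_x\log p_T|^2\le C_M(1+d^2/T).\label{e:LY}
\end{gather}
Here \eqref{e:BL} is the Bakry--Ledoux inequality \cite{EKS}, and \eqref{e:Gauss} is proved in \cite{JLZ}. The first part of \eqref{e:LY} follows from the Li--Yau inequality \cite{GaMo}, and the second from Hamilton's estimate \cite{JZ} together with \eqref{e:Gauss}.

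From \eqref{e:Gauss} and the Bishop--Gromov inequality we get, for $T\le\frac12$ and every probability measure $\zeta$,
\be\label{e:double}
 p_T\le C_MT^{-N/2},\qquad(1+d^2/T)\,p_T\le C_M\,p_{2T},\qquad W_2(P_T\zeta,\zeta)\le C_M\sqrt T .
\ee
In the same way, for $g\ge0$ and $2S\le S'\le1$,
\be\label{e:Harnack}
 P_Sg(y)\le C_M\,(S'/S)^{N/2}\,e^{C_Md^2/S'}\,P_{S'}g(x).
\ee

We also use the identity
\be\label{e:split}
 \int|\delta f(x,y)|^2p_T(x,y)\,dy=\Var_Tf(x)+\Bigl(\int_0^T\Delta P_Sf(x)\,dS\Bigr)^2 .
\ee
By \eqref{e:Poinc}, \eqref{e:BL} and the Cauchy--Schwarz inequality, it implies that for $T\le 1$
\be\label{e:Hardy}
 \int|\delta f|^2p_T\,dy\le C_MT\int P_S|\nabla f|^2\,\omega_T(dS),
\ee
where $\omega_T$ is the probability measure $\frac12\delta_T+\frac14(TS)^{-1/2}dS$ on $(0,T]$.

\subsection{Heat flow on forms}
Let $\vec P_T$ be the Hodge heat semigroup on square integrable $1$-forms. It is self-adjoint and satisfies $\vec P_T\,df=dP_Tf$, see \cite{Gigli}. Moreover
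\be\label{e:HSU}
 |\vec P_T\,\omega|\le e^{-KT}P_T|\omega| .
\ee
This is due to Hess, Schrader and Uhlenbrock \cite{HSU} for manifolds, and to Braun \cite{Braun} for $\mathrm{RCD}(K,\infty)$ spaces.

Let $f,g$ be Lipschitz. By \eqref{e:HSU}, the formula $a\otimes b\mapsto\int\langle a\,df,\vec P_T(b\,dg)\rangle$ defines a functional on linear combinations of indicators of rectangles which is bounded by the $L^1$ norm for the measure $e^{-KT}|\nabla f|(x)|\nabla g|(y)\,p_T\,dx\,dy$. Hence there is a function $\vec p_T[f,g]$ on $M\times M$ such that
\begin{gather}
 \iint a(x)b(y)\,\vec p_T[f,g]=\int\langle a\,df,\vec P_T(b\,dg)\rangle
 \quad\text{for bounded } a,b,\label{e:vecp}\\
 |\vec p_T[f,g](x,y)|\le e^{-KT}|\nabla f|(x)\,|\nabla g|(y)\,p_T(x,y).\label{e:dom}
\end{gather}
Self-adjointness gives $\vec p_T[f,g](x,y)=\vec p_T[g,f](y,x)$.

\section{A Bochner formula on pairs of points}\label{sec:bochner}

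Let $u$ and $\psi$ be bounded with $\inf u>0$. For $s,\si>0$ put $v=P_su$ and $f=P_\si\psi$. These functions are Lipschitz and have bounded Laplacians. We regard $E_T=E_T(v,f)$ as a function of $(s,\si)$ and write $E_T'=(\pd_s-\pd_\si)E_T$.

\begin{definition}
For $0<T<\infty$ let
\begin{gather*}
 D_T(x,y)=\bigl(|\nabla f|^2(x)+|\nabla f|^2(y)\bigr)p_T-2e^{KT}\vec p_T[f,f],\qquad G_T=\iint\hat v\,D_T,\\
 Z_T=-2\,\pd_TE_T+4\iint\hat v\;\delta f\,\langle\nabla f(x),\nabla_xp_T\rangle .
\end{gather*}
\end{definition}

By \eqref{e:dom},
\be\label{e:Dpos}
 D_T\ge\bigl(|\nabla f|(x)-|\nabla f|(y)\bigr)^2p_T\ge0 .
\ee

\begin{lemma}\label{l:bochner}
One has $E_T'\ge G_T+(e^{KT}-1)Z_T$. If $K\ge0$, then also $E_T'\ge e^{-KT}G_T$.
\end{lemma}

\begin{proof}
Write $p=p_T$, $\vec p=\vec p_T$ and $z=f(x)-f(y)$. The function $\Lambda$ and its derivatives are evaluated at $(v(x),v(y))$. In this notation
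$$
 Z_T=-\iint z^2\Lambda\,\pd_Tp-4\iint z\Lambda\langle\nabla f,\nabla_xp\rangle .
$$
By symmetry in $x$ and $y$,
$$
 E_T'=\iint\bigl(z^2\Lambda_1\Delta v(x)-2z\Lambda\,\Delta f(x)\bigr)p .
$$
For fixed $y$, the chain rule gives
$$
 z^2\Lambda_1\Delta v-2z\Lambda\Delta f
 =\Delta_x(z^2\Lambda)-4\operatorname{div}_x(z\Lambda\nabla f)+2\Lambda|\nabla f|^2-z^2\Lambda_{11}|\nabla v|^2 .
$$
We integrate by parts, use $\Delta_xp=\pd_Tp$, and symmetrize. The result is $E_T'=Q-Z_T$, where
\begin{align*}
 Q={}&\iint\Lambda\bigl(|\nabla f|^2(x)+|\nabla f|^2(y)\bigr)p\\
 &-\frac12\iint z^2\bigl(\Lambda_{11}|\nabla v|^2(x)+\Lambda_{22}|\nabla v|^2(y)\bigr)p .
\end{align*}
Note that $Q\ge0$.

Now we express $Z_T$ through $\vec p$. Let $W$ be a smooth function of the four quantities $f(x),v(x),f(y),v(y)$. Expand $\nabla_yW$ and $\nabla_x\nabla_yW$ by the chain rule, and pair them with $\vec p$ by the rule $\vec p\cdot(\nabla g(x)\otimes\nabla h(y))=\vec p\,[g,h]$. Then
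\be\label{e:parts}
\begin{aligned}
 \iint\vec p\cdot\nabla_x\nabla_yW&=-\iint W\,\pd_Tp,\\
 \iint\vec p\cdot(\nabla f\otimes\nabla_yW)&=\iint W\,\langle\nabla f,\nabla_xp\rangle .
\end{aligned}
\ee
Indeed, if $W=a(x)b(y)$, then by \eqref{e:vecp} the left-hand sides are $\int\langle da,dP_Tb\rangle$ and $\int a\langle df,dP_Tb\rangle$, as required. This covers polynomials in the four quantities, and the general case follows by $C^2$ approximation.

The Leibniz rule gives
$$
 \nabla_x\nabla_y(z^2\Lambda)=z^2\Lambda_{12}\nabla v\otimes\nabla v+2\Lambda\,\nabla f\otimes\nabla f
 +2\nabla f\otimes\nabla_y(z\Lambda)-2\nabla_x(z\Lambda)\otimes\nabla f .
$$
Pair this with $\vec p$ and integrate. The last two terms contribute equally, by symmetry. Hence \eqref{e:parts} yields
$$
 Z_T=\iint\bigl(z^2\Lambda_{12}\,\vec p\,[v,v]+2\Lambda\,\vec p\,[f,f]\bigr).
$$
Therefore
$$
 Q-e^{KT}Z_T=G_T-\frac12\iint z^2\Bigl(\bigl(\Lambda_{11}|\nabla v|^2(x)+\Lambda_{22}|\nabla v|^2(y)\bigr)p+2e^{KT}\Lambda_{12}\,\vec p\,[v,v]\Bigr).
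$$
The last integrand is nonpositive by \eqref{e:dom} and the concavity of $\Lambda$. Thus $Q-e^{KT}Z_T\ge G_T$, which is the first assertion. For $K\ge0$ we have $Q-Z_T\ge e^{-KT}(Q-e^{KT}Z_T)$, which gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exact}]
The function $s\mapsto E_T(P_su,P_{\tau-s}\psi)$ is continuous on $[0,\tau]$. By Lemma~\ref{l:bochner} with $K=0$, it is nondecreasing.
\end{proof}

\begin{remark}\label{r:infty}
If $s=\infty$ or $T=\infty$, the inequality of Theorem~\ref{t:exact} holds for every $K$. For $s=\infty$ its left-hand side vanishes. For $T=\infty$, the operator $P_s\otimes P_s$ is symmetric on $L^2(M\times M)$, and Jensen's inequality gives $|\delta P_s\psi|^2\le(P_s\otimes P_s)|\delta\psi|^2$ and $(P_s\otimes P_s)\hat u\le\widehat{P_su}$.
\end{remark}

\section{Estimates of the error terms}\label{sec:estimates}

Fix a density $u$ and a bounded function $\psi$ with $\int\psi=0$. We apply the previous section to $\bar u=u+t^3$, so from now on
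$$
 v=P_s\bar u,\qquad f=P_\si\psi,\qquad e=e(s,\si)=\int v\,|\nabla f|^2 .
$$
Let $\Sigma=\{(s,\si):s,\si>0,\ s+\si\in I\}$. All estimates below are uniform in $u$ and $\psi$.

Put $\bar D_T(x)=\int D_T(x,y)\,dy$. By \eqref{e:vecp} with $b=1$,
\be\label{e:Dbar}
\begin{aligned}
 \bar D_T&=|\nabla f|^2+P_T|\nabla f|^2-2e^{KT}\langle\nabla f,\nabla P_Tf\rangle\\
 &=|\nabla f-e^{KT}\nabla P_Tf|^2+\bigl(P_T|\nabla f|^2-e^{2KT}|\nabla P_Tf|^2\bigr).
\end{aligned}
\ee
Both terms in the last line are nonnegative.

\begin{lemma}\label{l:basic}
Let $(s,\si)\in\Sigma$, $s\ge \exp(-L^2)$ and $T\in I$. Then
\begin{enumerate}
\item $\int v\bar D_T\lesssim L^2G_T$;
\item $e(s,\si)\lesssim L^2(G_T+E_T/T)$;
\item $e(s+T,\si)\lesssim e(s,\si)+L^2G_T$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $t^3\le v\lesssim s^{-N/2}$, so \eqref{e:mean} gives $v(x)\lesssim L^2\hat v(x,y)$. This proves (1). By \eqref{e:Dbar} and \eqref{e:Poinc}, $|\nabla f|^2\lesssim\bar D_T+T^{-1}\int|\delta f|^2p_T\,dy$, which gives (2). By \eqref{e:Dpos}, $P_T|\nabla f|^2\le2|\nabla f|^2+2\bar D_T$, which gives (3).
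\end{proof}

We call a function $\Ng\ge0$ on $\Sigma$ \emph{negligible} if, for every $m$,
$$
 \sup_{\tau\in I}\int_0^\tau\Ng(s,\tau-s)\,ds\le C_m\,t^m\|\psi\|^2 .
$$
The letter $\Ng$ denotes various negligible functions independent of $T$. For example, for $T\in I$,
\be\label{e:long}
 \iint_{d>L\sqrt T}\hat v\,\bigl(|\delta f|^2+|\nabla f|^2(x)\bigr)(1+d^2/T)\,p_T\le\Ng .
\ee
Indeed, in this region $(1+d^2/T)p_T\le t^{-C}\exp(-L^2/6)$. If $s\ge\si$, then $v\le t^{-C}$. If $\si\ge s$, then $\sup|f|+\Lip f\le t^{-C}\|\psi\|$, while $\iint\hat v\le2$. In both cases the integral is at most $\exp(-L^2/7)(\|\psi\|^2+\|\nabla f\|^2)$. This is negligible because $\int_0^\infty\|\nabla P_\si\psi\|^2d\si\le\|\psi\|^2$.

Our first estimate of $E_T'$ loses a power of $L$, but holds everywhere.

\begin{lemma}\label{l:crude}
For $(s,\si)\in\Sigma$ and $T\in I$,
$$
 E_T'\ge\tfrac12G_T-CL^4E_T-\Ng .
$$
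\end{lemma}

\begin{proof}
For $K\ge0$ this follows at once from Lemma~\ref{l:bochner}. For $K<0$ we need an upper bound for $TZ_T$. By \eqref{e:LY},
$$
 TZ_T\le CE_T+CT\iint\hat v\,|\nabla f|^2(x)(1+d^2/T)\,p_T .
$$
For $s<\exp(-L^2)$ the last term is at most $t^{-C}\|\psi\|^2$. This is negligible, since the range of $s$ is so short. For the other $s$, by \eqref{e:long}, \eqref{e:mean} and Lemma~\ref{l:basic}, it is at most
$$
 CTL^2\bigl(e(s,\si)+e(s+T,\si)\bigr)+\Ng\le CL^4E_T+CTL^4G_T+\Ng .
$$
Since $TL^4=o(1)$, the claim follows from Lemma~\ref{l:bochner}.
\end{proof}

To obtain the sharp constant we introduce the Taylor remainder
$$
 r_T(x,y)=\delta f(x,y)-2T\langle\nabla f(x),\nabla_x\log p_T(x,y)\rangle,\qquad R_T=\iint\hat v\,r_T^2\,p_T .
$$
The definition of $Z_T$ and the Cauchy--Schwarz inequality give
\be\label{e:Z}
 \bigl|Z_T+2\,\pd_TE_T-4E_T/T\bigr|\le 3\,T^{-1}\sqrt{E_TR_T}.
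\ee
Let $\Sigma_0=\{(s,\si)\in\Sigma:\ s\ge t/\Theta,\ s+\si\le t\sqrt\Theta\}$.

\begin{lemma}\label{l:remainder}
Let $(s,\si)\in\Sigma_0$, $T\in[t/\Theta,t\sqrt\Theta]$ and $s'\in[t\Theta/4,t\Theta/2]$. Then
$$
 R_T(s,\si)\le\Theta^CT\bigl(G_T(s',\si)+T\,e(s',\si)\bigr)+\Ng(s,\si).
$$
\end{lemma}

\begin{proof}
Let $v_1=P_{t\Theta/16}\bar u$ and $v_2=P_{s'}\bar u$. By \eqref{e:Harnack}, $\hat v(x,y)\le\Theta^Cv_1(x)$ when $d\le L\sqrt T$, and
\be\label{e:v12}
 P_Sv_1\lesssim v_2\qquad\text{for } 0\le S\le T .
\ee
The pairs with $d>L\sqrt T$ make a negligible contribution to $R_T$, by \eqref{e:LY} and \eqref{e:long}. Put
$$
 Y=\bar D_T+T\bigl(|\nabla f|^2+P_T|\nabla f|^2\bigr).
$$
By Lemma~\ref{l:basic} at the point $(s',\si)$, it suffices to prove that
\be\label{e:goal}
 \iint v_1(x)\,r_T^2\,p_T\lesssim T\int v_2Y .
\ee

Let $g=P_Tf-f$ and $\xi(x,y)=\langle\nabla f(x),\nabla_x\log p_T\rangle$. For a bounded function $h$ we have $\int h(y)\xi\,p_T\,dy=\langle\nabla f,\nabla P_Th\rangle$. Apply the first inequality in \eqref{e:Poinc} to a countable dense set of $h\in C(M)$. By duality,
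$$
 2T\int\xi^2p_T\,dy\le(1+CT)|\nabla f|^2\qquad\text{almost everywhere.}
$$
Since $\int\xi\,p_T\,dy=0$, we obtain from \eqref{e:Poinc} and \eqref{e:Dbar} that
$$
 \int r_T^2\,p_T\,dy=g^2+\Var_Tf-4T\langle\nabla f,\nabla P_Tf\rangle+4T^2\int\xi^2p_T\,dy\le g^2+CTY .
$$

It remains to estimate $g=P_Tg+(g-P_Tg)$. By \eqref{e:Dbar} and \eqref{e:BL},
$$
 T|\Delta P_Tf|^2\lesssim Y,\qquad|\nabla g|^2\lesssim Y .
$$
Since $P_Tg=\int_0^TP_S\Delta P_Tf\,dS$, the first of these gives $(P_Tg)^2\lesssim\int_0^TP_SY\,dS$. The second and \eqref{e:Hardy} give $(g-P_Tg)^2\lesssim T\int P_SY\,\omega_T(dS)$. Integrating against $v_1$ and using \eqref{e:v12}, we get \eqref{e:goal}.
\end{proof}

\section{Lower bound for the curvature of the kernel}\label{sec:kernel}

\begin{proposition}\label{p:kernel}
Let $k$ be given by \eqref{e:k}. If $t$ is sufficiently small, then
$$
 \B(u,\psi)\ge(K-C_M\al)\,\A(u,\psi)
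$$
for both means, all densities $u$ and all bounded $\psi$. If $K=0$, then $\B\ge\frac t2\A$.
\end{proposition}

\begin{proof}
We may assume that $\int\psi=0$ and $\A(u,\psi)=1$. Since $\Delta_k=\int(P_\tau-1)\,\nu(d\tau)$, formulas \eqref{e:AB} and \eqref{e:TA} give $2\B=\int b\,d\nu$, where
$$
 b(\tau)=\T(P_\tau u)-\A(u,P_\tau\psi)+z(\tau),\qquad z(\tau)=\A(u,P_\tau\psi-\psi).
$$
Note that $\A=\int E_T\,\nu(dT)$ and
\be\label{e:triangle}
 \A(u,P_\tau\psi)\le2+2z(\tau).
\ee
If $K=0$, then $b\ge0$ by \eqref{e:TA}, Theorem~\ref{t:exact} and Remark~\ref{r:infty}, and $b(\infty)\ge z(\infty)=1$. This proves the last assertion. From now on $K\ne0$. We assume that $\B\le K$, as otherwise we are done.

\medskip
\textit{Step 1. Separating $\nu_1$.}
Write $\A=\A_0+\A_1$ according to $\nu=\nu_0+\nu_1$. Let $F=\int P_\tau\,\nu_1(d\tau)$. The kernel of $F$ is at least $t/C$. Hence
\be\label{e:floor}
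 \T(Fu)\gtrsim t\,\T(1)\ge t\,\A(1,\psi)\gtrsim t^2\|\psi\|^2 .
\ee
By Theorem~\ref{t:exact} for $K>0$ and Remark~\ref{r:infty} for $K<0$, we have $E_T(u,P_\tau\psi)\le E_T(P_\tau u,\psi)$ whenever $\tau$ or $T$ lies in the support of $\nu_1$.

For $\tau$ in that support, this fact, \eqref{e:TA} and \eqref{e:triangle} give $b(\tau)\ge\frac12\T(P_\tau u)-1$. For $\tau\in I$ we get
$$
 b(\tau)\ge a(\tau)+z(\tau)-t^3\T(1),\qquad a(\tau):=\A_0(P_\tau\bar u,\psi)-\A_0(u,P_\tau\psi).
$$
Since $t^3|\nu_0|=o(t)$, it follows from \eqref{e:floor} that
\be\label{e:B1}
 2\B\ge\int(a+z)\,d\nu_0+\tfrac14\T(Fu)-t .
\ee

\medskip
\textit{Step 2. A priori bounds.}
On $\Sigma$ consider the probability measure $\pi=n(s+\si)\,ds\,d\si$ and the functions
$$
 \Phi=\int E_T\,\nu_0(dT)=\A_0(P_s\bar u,P_\si\psi),\qquad\G=\int G_T\,\nu_0(dT).
$$
By Lemma~\ref{l:crude},
\be\label{e:crude}
 \Phi'\ge\tfrac12\G-\ell\,\Phi-\Ng,\qquad\ell=CL^4 .
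\ee
We integrate this along the segment $s+\si=\tau$, noting that $\ell\tau=o(1)$. Put $y=\A_0(u,P_\tau\psi)$ and $\eta=t^{10}\|\psi\|^2$. Since $\Phi(0,\tau)\ge y$ and $\Phi(\tau,0)=y+a$, Gronwall's inequality gives
\be\label{e:Gronwall}
 a\ge\tfrac14\int_0^\tau\G\,ds-\ell\tau y-\eta,\qquad
 e^{-\ell\tau}y-\eta\le\Phi\le e^{\ell\tau}(y+a)+\eta .
\ee
By \eqref{e:triangle}, the function $m=a+z+2\ell\tau+\eta$ therefore satisfies $m\ge\frac12z+\frac14\int_0^\tau\G\,ds$. By \eqref{e:B1},
$$
 \int m\,d\nu_0+\tfrac14\T(Fu)\le2K+t+2\ell+|\nu_0|\eta .
$$
By \eqref{e:floor}, the last term can be absorbed into the left-hand side. Hence
\be\label{e:apriori}
 t^2\|\psi\|^2+\int(a_++z)\,d\nu_0+\int\G\,d\pi\lesssim L^4 .
\ee
In particular, negligible functions have $\pi$-integrals smaller than every power of $t$.

Let $A=\A_0(u,\psi)\in[0,1]$. Then $|y-A|\le2\sqrt z+z$. The distribution of $s+\si$ under $\pi$ is $\tau\nu_0\le t\Theta\nu_0$. Thus \eqref{e:Gronwall} and \eqref{e:apriori} imply that
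\be\label{e:Phi}
 \int|\Phi-A|\,d\pi\lesssim t^{1/3}.
\ee
Integrating Lemma~\ref{l:basic}(2) against $T\nu_0(dT)$ gives $e\lesssim L^2(\Phi+t\Theta\G)$ for $s\ge t/\Theta$. Hence, for a suitable $C$,
\be\label{e:e}
 \int_{s\ge t/\Theta}(e-CL^2)_+\,d\pi\lesssim t^{1/4}.
\ee

\medskip
\textit{Step 3. The errors are small.}
Let $J=I\setminus[2t/\Theta,\,t\sqrt\Theta/2]$. By \eqref{e:nu0},
\be\label{e:small}
 \int_JT\,\nu_0(dT)+\pi(\Sigma\setminus\Sigma_0)\lesssim\Theta^{-\al/2},
 \qquad t^{-2}\Theta^{-3}\lesssim n\lesssim t^{-2}\Theta^2\ \text{ on } I .
\ee
We claim that
\be\label{e:errors}
 L^4\int_{\Sigma_0}\int_JE_T\,\nu_0(dT)\,d\pi=o(1),\qquad
 \int_{\Sigma_0}\int_{T\le t\sqrt\Theta}R_T\,\nu_0(dT)\,d\pi=o(1).
\ee

By \eqref{e:mean} and \eqref{e:Hardy},
$$
 \int_JE_T\,\nu_0(dT)\lesssim\int e(s+S,\si)\,\omega(dS),\qquad\omega=\int_J\omega_T\,T\nu_0(dT).
$$
By \eqref{e:small}, $|\omega|\lesssim\Theta^{-\al/2}$, and $\omega\le t\Theta^C\nu_0$ on $I$. For $S\in I$ we use Lemma~\ref{l:basic}(3). For $S<t/\Theta$, the shift $(s,\si)\mapsto(s+S,\si)$ maps $\Sigma_0$ into $\Sigma\cap\{s\ge t/\Theta\}$ and sends $\pi|_{\Sigma_0}$ to a measure bounded by $C\pi$. Now \eqref{e:e} and \eqref{e:apriori} bound the first double integral in \eqref{e:errors} by $C(L^2\Theta^{-\al/2}+t^{1/4}+t\Theta^C)$. This proves the first claim.

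For the second, average Lemma~\ref{l:remainder} over $s'$. If $(s,\si)$ is distributed according to $\pi|_{\Sigma_0}$ and $s'$ is uniform, then $(s',\si)\in\Sigma$. The distribution of $(s',\si)$ has density at most $4|\nu_0|/t\Theta\lesssim t^{-2}$, so it is bounded by $\Theta^C\pi$. By \eqref{e:apriori} and \eqref{e:e}, the second double integral is $O(t\Theta^C)$.

\medskip
\textit{Step 4. Integration over scales.}
Choose a Lipschitz function $\chi(T)\in[0,1]$ which equals $1$ on $I\setminus J$, vanishes outside $[t/\Theta,t\sqrt\Theta]$, and satisfies $T|\pd_T\chi|\le C$. On $\Sigma_0$ we bound $\chi E_T'$ by Lemma~\ref{l:bochner} and \eqref{e:Z}, and $(1-\chi)E_T'$ by Lemma~\ref{l:crude}. Put $h(T)=(e^{KT}-1)n(T)$. Integrating the term with $\pd_TE_T$ by parts, we obtain
\begin{align*}
 \Phi'\ge{}&\int\chi\,\bigl(2\,\pd_Th+4h/T\bigr)E_T\,dT\\
 &-CL^4\int_JE_T\,\nu_0(dT)-C\int\chi\sqrt{E_TR_T}\,\nu_0(dT)-\Ng .
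\end{align*}
Since $T\pd_Tn=(-2\pm\al)n$,
$$
 2\,\pd_Th+4h/T=2Ke^{KT}n\pm2\al h/T\ge\bigl(2K-2\al|K|-o(1)\bigr)n .
$$
We integrate over $\Sigma_0$ using \eqref{e:errors}, \eqref{e:Phi} and the Cauchy--Schwarz inequality. On $\Sigma\setminus\Sigma_0$ we use \eqref{e:crude}, \eqref{e:Phi} and \eqref{e:small}. This gives
$$
 \int a\,d\nu_0\ge\int\Phi'\,d\pi\ge2(K-\al|K|)A-o(1).
$$
Hence, by \eqref{e:B1},
\be\label{e:B2}
 \B\ge(K-\al|K|)A+\tfrac18\T(Fu)-o(1).
\ee
Since $A\le1$, this finishes the proof for $K<0$.

\medskip
\textit{Step 5. The case $K>0$.}
Now \eqref{e:B2} shows that $\T(Fu)\le C_M$. It remains to prove that $1-A=\A_1(u,\psi)\le C_M\al+o(1)$.

Let $\tau\in[t,2t]$, $g=P_\tau\psi$ and $F^+=t\int_t^{\al^2+t}S^{-1/2}P_S\,dS$. For $T\in[t,\al^2]$, apply \eqref{e:split} to $P_tg$. By \eqref{e:BE}--\eqref{e:BL} and the Cauchy--Schwarz inequality,
$$
 \int|\delta P_tg|^2p_T\,dy\le2T\,P_{T+t}|\nabla g|^2+C_M\al\int_t^{\al^2+t}S^{-1/2}P_S|\nabla g|^2\,dS .
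$$
We integrate against $\nu_1(dT)\,u(x)\,dx$. Since $|\nu_1|\le2\al t$, we get from \eqref{e:mean} and \eqref{e:Poinc} that
$$
 \A_1(u,P_{t+\tau}\psi)\le C_M\al^2\int F^+u\,|\nabla g|^2\le\frac{C_M\al^2}t\iint F^+u(x)\,|\delta\psi|^2p_\tau .
$$
For small $t$ we have $F^+u\le2Fu$, because the kernel of $F^+-F$ is $O(t^2)$. By \eqref{e:Harnack} with $S=t$ and $S'=2t$, we have $Fu(x)\le C_Me^{C_Md^2/t}F^+u(y)$. So \eqref{e:mean} gives $F^+u(x)\le C_M(1+d^2/t)\widehat{Fu}(x,y)$. By \eqref{e:double},
$$
 \A_1(u,P_{t+\tau}\psi)\le C_M\al^2\,t^{-1}E_{2\tau}(Fu,\psi).
$$
Finally, $\A_1(u,\psi)\le2\A_1(u,P_{t+\tau}\psi)+2z(t+\tau)$. We average this over $\tau\in[t,2t]$. Since $n\ge\al/(C_Mt^2)$ on $[t,4t]$, \eqref{e:apriori} and \eqref{e:TA} yield
$$
 \A_1(u,\psi)\le C_M\al\,\A_0(Fu,\psi)+o(1)\le C_M\al\,\T(Fu)+o(1).
$$
This completes the proof.
\end{proof}

\section{Curvature and spectrum of the graph}\label{sec:graph}

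Let $\Gamma=\Gamma(X,\mu,\al)$, and let $\tilde k$ be its kernel, equal to $k(x_i,x_j)$ on $V_i\times V_j$. By \eqref{e:double} and \eqref{e:LY},
\be\label{e:kbounds}
 t/C\le k\le t^{-C},\qquad\Lip\log k(\cdot,y)\le t^{-2},\qquad|\tilde k/k-1|\lesssim\ep t^{-2}.
\ee
By \eqref{e:w}, $\ep=\exp(-t^{-1/2})$ is smaller than every power of $t$.

\begin{lemma}\label{l:stable}
There is an absolute constant $c_0$ with the following property. Let $R\ge2$, $|\kappa|\le R$ and $\gamma\le R^{-c_0}$. Let $k,\tilde k$ be symmetric kernels with $R^{-1}\le k\le R$ and $|\tilde k/k-1|\le\gamma$. If $\B\ge\kappa\A$ for $k$, then $\tilde\B\ge(\kappa-R^{c_0}\gamma)\tilde\A$ for $\tilde k$.
\end{lemma}

\begin{proof}
In this proof all constants are absolute. By symmetry,
$$
 2\B=\iiint\Bigl(|\delta\psi(x,y)|^2\Lambda_1\cdot(u(z)-u(x))+2\hat u(x,y)\,\delta\psi(x,y)\,\delta\psi(x,z)\Bigr)k(x,y)k(x,z).
$$
Put
\begin{gather*}
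 a=\iint|\delta\psi|^2\hat u,\qquad b=\iint|\delta\psi|^2\Lambda_1=\iint|\delta\psi|^2\Lambda_2,\\
 h=\iiint\hat u(x,y)\,|\delta\psi(x,y)|\,|\delta\psi(x,z)| .
\end{gather*}
By Jensen's inequality and \eqref{e:tangent},
$$
 \int\hat u(x,y)\,dy\le\Lambda(u(x),1)\le\hat u(x,z)+\Lambda_2(u(x),u(z)).
$$
Hence $h^2\le a(a+b)$. It follows that $|\tilde\B-\B|\le\gamma R^C(a+b)$, and that
$$
 2\B\ge R^{-2}b-R^2a-2R^2h\ge\tfrac12R^{-2}b-R^Ca .
$$
Since $a\le2R\A$, we get $a+b\le R^C(\B-\kappa\A+\A)$. Also $|\tilde\A-\A|\le\gamma\A$. Therefore
$$
 \tilde\B-\kappa\tilde\A\ge(1-\gamma R^C)(\B-\kappa\A)-\gamma R^C\A\ge-2\gamma R^C\tilde\A ,
$$
provided that $c_0$ is large enough.
\end{proof}

\begin{proposition}\label{p:graph}
If $\ep$ is sufficiently small, then the three curvatures of $\Gamma$ listed in Theorem~\ref{t:main} are at least $K-C_M\al$. If $K=0$, they are nonnegative.
\end{proposition}

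\begin{proof}
For the entropic and Bakry--\'Emery curvatures, combine Proposition~\ref{p:kernel}, Lemma~\ref{l:stable} and \eqref{e:kbounds}. The loss is $O(\ep t^{-C})=o(t)$.

For the Ollivier curvature let $d'=d+\sqrt\ep\,1_{x\ne y}$. Let $f$ be $1$-Lipschitz on $(X,d')$ with $f(x)-f(y)=d'(x,y)$, $x\ne y$, and write $d=d(x,y)$. The function $f_1=\min_i\,(f(x_i)+d(x_i,\cdot))$ is $1$-Lipschitz on $M$, and $f_2=f-f_1$ takes values in $[0,\sqrt\ep]$ on $X$. Hence $f_1(x)-f_1(y)=d$, $f_2(x)=\sqrt\ep$ and $f_2(y)=0$. By \eqref{e:BE} and \eqref{e:kbounds},
\begin{align*}
 \Delta_\Gamma f_1(x)-\Delta_\Gamma f_1(y)&\le d\int(e^{-KT}-1)\,\nu_0(dT)+\ep t^{-C},\\
 \Delta_\Gamma f_2(x)-\Delta_\Gamma f_2(y)&\le-\sqrt\ep\sum_i\mu_i\min\{k(x,x_i),k(y,x_i)\}.
\end{align*}
In the first line we dropped the contribution of $\nu_1$, which is nonpositive. The integral equals $-K+o(1)$, and it vanishes if $K=0$. The sum is at least $t/C$, so half of the second line absorbs $\ep t^{-C}$. This settles the case $K\le0$, and also the case $d\ge\ep^{1/4}$, where $d'=(1+o(1))d$. If $d<\ep^{1/4}$, then by \eqref{e:kbounds} the sum is at least $|\nu|/2\ge2K$, and the assertion follows again.
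\end{proof}

\begin{proposition}\label{p:spectrum}
As $\ep\to0$, $(1-\Delta_\Gamma)^{-1}\Pi\to(1-\Delta)^{-1}$ in operator norm.
\end{proposition}

\begin{proof}
We have $\Delta_k=-\Psi(-\Delta)$, where $\Psi(0)=0$ and $\Psi(\la)=\int(1-e^{-T\la})\,\nu(dT)$ for $\la>0$. The function $\Psi$ is increasing, and $\Psi(\la)\to\la$ locally uniformly. Hence $(1+\Psi(\la))^{-1}\to(1+\la)^{-1}$ uniformly on $[0,\infty)$.

By \eqref{e:kbounds}, $\Delta_{\tilde k}-\Delta_k\to0$ in norm. The operator $\Delta_{\tilde k}$ coincides with $\Delta_\Gamma$ on $L^2(X,\mu)$. On the orthogonal complement it is multiplication by $-\int\tilde k(x,y)\,dy\le-|\nu|/2$, so its resolvent there tends to zero.
\end{proof}

\section{Transport distances and proof of theorems}\label{sec:transport}

We compare $\W$ and $W_2$ by regularizing curves of measures with the heat flow. This method comes from \cite{GM}; for nonlocal kernels in Euclidean space see \cite{SW}. In this section $\Lambda$ is the logarithmic mean, $\Gamma=\Gamma(X,\mu,\al)$ and $\min\mu_i\ge\ep^q$.

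We identify a measure on $X$ with the corresponding piecewise constant density on $M$. This moves it by at most $\ep$ in $W_2$. By continuity, it suffices to consider positive densities $u_0,u_1$ on $X$. We fix $s\in(0,1)$. The terms $o(1)$ below may depend on $s$ and $q$, but not on $u_0,u_1$.

\begin{lemma}\label{l:lower}
$W_2(u_0,u_1)\le(e^{-Ks}+o(1))\,\W(u_0,u_1)+C\sqrt s$.
\end{lemma}

\begin{proof}
Let $u$ be a density on $X$ and $\phi$ a Lipschitz function on $M$. Put $f=P_s\phi$ and $Y=\int|\nabla\phi|^2P_su$. Near the time $s$ the heat kernel is positive and continuous. Hence $P_{s+T}u=(1+o(1))P_su$ for $T\in I$. Also, $\Lip f$ and $\sup|\Delta f|$ are at most $C_s\sqrt Y$. By \eqref{e:mean}, \eqref{e:split}, \eqref{e:Poinc} and \eqref{e:BE}, for $T\in I$,
$$
 E_T(u,f)\le(1+o(1))\,T\int uP_T|\nabla f|^2+C_sT^2Y\le(e^{-2Ks}+o(1))\,TY .
$$
Since $|\nu_1|\le t$ and $|f-\Pi f|\le2\ep\Lip f$, it follows that $\A_\Gamma(u,\Pi f)\le c^2Y$, where $c=e^{-Ks}+o(1)$.

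Let $u_r$, $r\in[0,1]$, be a smooth curve of densities on $X$. Let $\phi_r$ be the Hopf--Lax evolution of a Lipschitz function $\phi_0$. Then $\pd_r\phi_r\le-\frac12|\nabla\phi_r|^2$ almost everywhere \cite{AGS0}. With $Y_r=\int|\nabla\phi_r|^2P_su_r$ we get
$$
 \frac d{dr}\int\phi_r\,P_su_r\le-\tfrac12Y_r+c\,\|\dot u_r\|_{u_r}\sqrt{Y_r}\le\tfrac12c^2\|\dot u_r\|_{u_r}^2 .
$$
By Kantorovich duality, $W_2(P_su_0,P_su_1)\le c\,\W(u_0,u_1)$. Now use \eqref{e:double}.
\end{proof}

\begin{lemma}\label{l:upper}
$\W(u_0,u_1)\le e^{-Ks}W_2(u_0,u_1)+C\sqrt s+o(1)$.
\end{lemma}

\begin{proof}
We say that a curve $v_r$ of densities on $M$ has speed at most $c(r)$ if
$$
 \Bigl|\frac d{dr}\int\phi\,v_r\Bigr|\le c(r)\,\A(v_r,\phi)^{1/2}
$$
for all bounded $\phi$. By Jensen's inequality and \eqref{e:kbounds}, $\A(v,\phi)\le(1+o(1))\A_\Gamma(\Pi v,\phi)$ for $\phi\in L^2(X,\mu)$. Hence the $\W$-length of $\Pi v_r$ is at most $(1+o(1))\int c(r)\,dr$. We use curves of three kinds.

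(1) Let $u$ be $u_0$ or $u_1$, and let $u'$ be the average of $P_Su$ over $S\in[0,4t]$. Then $g=P_{4t}u'$ is obtained from $u$ by a symmetric Markov kernel $\bar p\lesssim tk$. For $v_r=(1-r)u+rg$ we have
$$
 \frac d{dr}\int\phi\,v_r=\iint u(x)\,\delta\phi\,\bar p,\qquad\hat v_r\ge r(1-r)\,\Lambda(u(x),g(y)).
$$
By the Cauchy--Schwarz inequality and \eqref{e:mean}, the square of the speed is at most
$$
 \frac{Ct}{r(1-r)}\iint u(x)\Bigl(1+\log^+u(x)+\log^+\frac1{g(y)}\Bigr)\bar p\le\frac{Ct\,(2+\log\sup u)}{r(1-r)} .
$$
Since $\log\sup u\le qt^{-1/2}$, the length of this curve is $o(1)$.

(2) Let $v_r=P_ru'$, $r\in[4t,s]$, and let $T\in[t,2t]$. By \eqref{e:BL} and \eqref{e:Poinc},
$$
 \Bigl|\frac d{dr}\int\phi\,v_r\Bigr|^2=\Bigl|\int u'\,\Delta P_{r-T}P_T\phi\Bigr|^2\lesssim\frac1{rt}\iint v_{r-T}(x)\,|\delta\phi|^2p_T .
$$
By \eqref{e:LY}, $v_{r-T}\lesssim v_r$ and $\Lip\log v_r\lesssim1/r$. So \eqref{e:mean} and \eqref{e:double} give
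$$
 v_{r-T}(x)\,p_T\lesssim(1+d/r)\,\hat v_r\,p_T\lesssim(1+\sqrt t/r)\,\hat v_r\,p_{2T}.
$$
Averaging over $T$, we find that the square of the speed is at most $Cr^{-1}(1+\sqrt t/r)$. The length is therefore at most $C\sqrt s+o(1)$.

(3) Let $\zeta_r$, $r\in[0,1]$, be a $W_2$-geodesic from $u_0'$ to $u_1'$, and let $v_r=P_s\zeta_r$. By \eqref{e:double}, its length $l$ equals $W_2(u_0,u_1)+o(1)$. By \eqref{e:BE} and \eqref{e:Poinc}, for every $T\in I$,
$$
 \Bigl|\frac d{dr}\int P_s\phi\,d\zeta_r\Bigr|^2\le l^2\,\frac{e^{-2Ks}+o(1)}{2T}\iint P_{s-T}\zeta_r(x)\,|\delta\phi|^2p_T .
$$
If $d\le L\sqrt T$, then $P_{s-T}\zeta_r(x)=(1+o(1))\hat v_r$, by positivity and continuity of the heat kernel. If $d>L\sqrt T$, then $|\nu_0|p_T=o(k)$ by \eqref{e:kbounds}. Averaging against $T\nu_0(dT)$ shows that the speed is at most $l(e^{-Ks}+o(1))$.

The first two curves join $u_i$ to $P_su_i'$, and the third joins $P_su_0'$ to $P_su_1'$. Adding the lengths gives the assertion.
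\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
For a fixed $\al$, the graphs $\Gamma(X^j,\mu^j,\al)$ satisfy (2) by Proposition~\ref{p:spectrum}. They satisfy (3) by Lemmas~\ref{l:lower} and~\ref{l:upper}, where first $j\to\infty$ and then $s\to0$. If $\al_j\to0$ slowly enough, then (2), (3) and the conclusion of Proposition~\ref{p:graph} remain valid for $\Gamma(X^j,\mu^j,\al_j)$. This proves the theorem for $K=0$.

For $K\ne0$ and large $j$, multiply all edge weights by $\theta_j=K/(K-C_M\al_j)$. This multiplies the Laplacian and the three curvatures by $\theta_j$, and $\W$ by $\theta_j^{-1/2}$. Thus (1) holds. Since $\theta_j\to1$, properties (2) and (3) persist.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:iff}]
Let $\Ric_M\ge K$. The Voronoi cells of a maximal $\ep$-separated set have volume at least $\ep^N/C_M$. So all parts of Theorem~\ref{t:main} apply to such sets, with $q=N+1$.

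Conversely, let $M$ be a limit of graphs $\Gamma_j$ of entropic curvature at least $K$. Let $\zeta_0,\zeta_1$ be probability measures of finite entropy on $M$. Averaging their densities over cells does not increase the entropy and moves them by at most $2\ep_j$ in $W_2$. Join the averaged measures by a $\W_{\Gamma_j}$-geodesic $\zeta^j_r$ along which the entropy is $K$-convex. By \eqref{e:conv},
$$
 W_2(\zeta^j_r,\zeta^j_{r'})\to|r-r'|\,W_2(\zeta_0,\zeta_1)
$$
uniformly in $r,r'$. Since $\mathcal P(M)$ is compact, a subsequence converges to a $W_2$-geodesic from $\zeta_0$ to $\zeta_1$. The entropy is lower semicontinuous, so the $K$-convexity inequality passes to the limit. Thus $M$ satisfies $\mathrm{CD}(K,\infty)$. Being infinitesimally Hilbertian, it is an $\mathrm{RCD}(K,\infty)$ space.
\end{proof}

\end{document}
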